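# Moving Centers of Projection and Castelnuovo Regularity of Smooth Fivefolds and Sixfolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\subset\mathbb P^N$ be a smooth nondegenerate complex projective variety of degree $d$ and codimension $e$. The Eisenbud–Goto conjecture predicts that $\operatorname{reg}X\le d-e+1$. In dimensions 5 and 6, Kwak obtained this bound up to the additive constants 10 and 20, which Chiantini, Chiarli and Greco lowered to 6 and 10. We remove the constants: the conjecture holds for every smooth fivefold and every smooth sixfold.

## §0. Introduction

Let $X\subset\mathbb P^N$ be a nondegenerate complex projective variety of dimension $n$, codimension $e$ and degree $d$. It is *$a$-regular* if $H^i(\mathcal I_X(a-i))=0$ for all $i>0$. The least such $a$ is denoted $\operatorname{reg}X$, and it controls the degrees of the equations of $X$ and of their syzygies. Eisenbud and Goto [EG] conjectured that
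$$\operatorname{reg}X\le d-e+1. \tag{0.1}$$

This is true for curves [GLP] and smooth surfaces [L]. For smooth threefolds and fourfolds see [R] and [K1]. It fails for singular varieties [MP]. For smooth varieties of arbitrary dimension and $e\ge2$, one has $\operatorname{reg}X\le n(d-2)+1$ [KP].

Kwak [K2] applied Lazarsfeld's generic projection method in dimensions 5 and 6, and proved (0.1) with errors 10 and 20. The error $(n-1)(n-2)/2$ of [CCG] improves these to 6 and 10. The errors come from fibers of the projection that quadrics do not separate. Every generator of higher degree needed for such a fiber worsens the bound.

In this note we prove (0.1) for all smooth fivefolds (Theorem 5.4) and all smooth sixfolds (Theorem 5.5). There are three main ideas.

1. Differentiating with respect to the center of projection lets us treat finitely many bad fibers without further generators (§2).
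2. If there are infinitely many bad fibers, 4-secant lines produce enough sections of $\omega_X(n-1)$ to compensate for the generators that are needed (Proposition 4.1).
3. If there are only finitely many, one such section usually suffices (Proposition 4.2).

The basic construction is Lazarsfeld's [L], and the use of inexact determinantal complexes goes back to [GLP]. Lemma 2.5 extends [K2, Lemma 2.1]. Differentiating a general linear form is a familiar device in the lifting problem [St]. Kodaira vanishing on multiple point loci, which we use in codimension two, was applied to regularity by Jones [J].

## §1. Basic background

From now on $X$ is smooth and irreducible, $n\in\{5,6\}$ and $e\ge2$. Put
$$m=n+1,\qquad k=d-e,\qquad W=H^0(\mathcal O_{\mathbb P^N}(1)),\qquad R_t=H^0(\mathcal O_X(t)).$$
Let $S_t\subset R_t$ consist of the restrictions of forms of degree $t$. Thus $X$ is *$t$-normal* if $S_t=R_t$.

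Let $\Lambda=\{x_0=\dots=x_m=0\}$ be a general center and $\pi:X\to\mathbb P^m$ the projection. A point $y\in\mathbb P^m$ corresponds to a space $L_y\cong\mathbb P^{e-1}$ containing $\Lambda$. The fiber $X_y=X\cap L_y$ has length $l(y)$, and we put $Y_i=\{y: l(y)\ge i\}$. We use Kleiman's transversality theorem freely, both for $\Lambda$ and for the family of spaces $L_y$.

**Theorem 1.1 (Mather [M]).** *The map $\pi$ is locally stable. Its fibers are curvilinear, except for finitely many fibers of length 3 when $n=6$. The curvilinear fibers with local lengths $\mu_1,\dots,\mu_s$ form a set of dimension at most $m-\sum(2\mu_i-1)$. In particular $\dim Y_i\le m-i$, and fibers of length $m$ are reduced.*

**Theorem 1.2.**

(a) [No], [KP] *The sheaf $\mathcal O_X$ is $k$-regular. Hence (0.1) holds if $X$ is $k$-normal.*

(b) (Barth, Larsen; see [L2, §3.2]) *If $e\le n-1$, then $H^1(\mathcal O_X)=0$. If $e\le n-2$, then $\mathcal O_X(1)$ generates $\operatorname{Pic}X$.*

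(c) [Z] *If $e\le n-2$, then $X$ is linearly normal. Consequently $\dim\operatorname{Sec}X\ge n+4$ if $e\ge4$.*

(d) [Z] *A proper linear subspace of dimension $a\ge n$ is tangent to $X$ along a set of dimension at most $a-n$.*

(e) [SV] *One has $H^0(\omega_X(n-1))\ne0$ unless $X$ is a scroll over a curve.*

Part (c) uses $n\in\{5,6\}$. It is Zak's linear normality theorem together with the nonexistence of Severi varieties of dimension 6.

**Lemma 1.3.** *Let $j\ge2$, and let $\Gamma$ be a finite scheme spanning $\mathbb P^t$ which is minimal among those that are not $j$-normal. Then $\operatorname{length}\Gamma\ge2t+j$, with equality if $t=1$.*

*Proof.* Let $\varphi\neq0$ be a functional on $\mathcal O_\Gamma$ killing the forms of degree $j$. By minimality the pairing $\varphi(ab)$ is nondegenerate. So the Hilbert function satisfies $h(1)+h(j-1)\le\operatorname{length}\Gamma$. Now $h(1)=t+1$, and $h$ is strictly increasing in this range. The case $t=1$ is clear. ∎

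The next lemma is a focal point count of the kind used in [NP, §2]; compare also [BE].

**Lemma 1.4.** *Let $\ell$ be a general member of an irreducible family of lines sweeping out a variety $\Sigma$ of dimension $n+s$, where $s\ge2$. Let $\mu_p$ be the length of $\ell\cap X$ at $p$. Let $\epsilon$ be the number of points $p$ that stay in a proper subvariety of $X$ as $\ell$ moves, and let $\gamma$ be the degree of the Gauss map of $\Sigma$ on $\ell$. Then*
$$\sum_{p\in\ell\cap X}(s\mu_p-1)+\epsilon+\gamma\le n+s-1 .$$
*In particular $X\subset\Sigma$ if $\sum\mu_p\ge4$. Moreover $s=2$ if $\sum\mu_p\ge5$, or if two of the $\mu_p$ exceed 1.*

*Proof.* Cut the family down to dimension $n+s-1$. The wedge product of its normal vector fields along $\ell$ is a vector of binary forms of degree $n+s-1$. After removing their common factor we obtain the Gauss map.

Near $p$ choose coordinates $u_1,\dots,u_n,g_1,\dots,g_e$ with $X=\{g=0\}$. On the total space of the family, let $\tau=0$ be the divisor traced by $p$. Each $g_i$ is divisible by $\tau^{\mu_p}$. A wedge of $n+s$ coordinate differentials contains at least $s$ of the $dg_i$, so it is divisible by $\tau^{s\mu_p-1}$. If $p$ stays in a proper subvariety, we may take $u_n$ divisible by $\tau$, and the wedge is then divisible by $\tau^{s\mu_p}$. This proves the inequality.

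The last assertions follow because $n\le6$. For example, $X\not\subset\Sigma$ would give $4s\le s+5$. ∎

We now set up Lazarsfeld's construction without assuming surjectivity. Let $\mathcal A=\pi_*\mathcal O_X$, let $V\subset W$ be a complement to $\langle x_0,\dots,x_m\rangle$, and put
$$F_j=\bigoplus_{i=0}^j\operatorname{Sym}^iV\otimes\mathcal O_{\mathbb P^m}(-i).$$
Let $\mathcal M_j$ and $Q_j$ be the image and cokernel of $F_j\to\mathcal A$. The support $Z_j$ of $Q_j$ is the set of $y$ for which $X_y$ is not $j$-normal.

Choose a locally free resolution $0\to B_1\to B_0\to\mathcal A\to0$ in which $B_0$ is a sum of line bundles mapping onto every $R_t$. Let $F$ be a summand of some $F_j$ spanned by monomials. Then $[F\to\mathcal A]$ is represented by a complex
$$K(F)=[\,F\oplus B_1\xrightarrow{\ \partial\ }B_0\,]$$
in degrees 0 and 1. Let $E(F)=\ker\partial$. Let $\mathfrak a(F)$ be the ideal of maximal minors of $\partial$, with zero set $Z(F)$. This ideal annihilates $\operatorname{coker}(F\to\mathcal A)$. The dual complex resolves a sheaf $G(F)$ which fits into
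$$0\to F^*\to G(F)\to\pi_*\omega_X(m+1)\to0 .$$

Exterior powers are always derived. For a complex $[A\to B]$ in degrees $-1,0$, the complex $\bigwedge^p$ has $\bigwedge^{p-i}B\otimes\operatorname{Sym}^iA$ in degree $-i$. It is a summand of the $p$-th tensor power. For $b\ge-1$ put
$$\Phi^b(F)=\textstyle\bigwedge^{\operatorname{rank}F+b}G(F)\otimes\det G(F)^{-1}.$$
Then $\Phi^0(F)$ and $\Phi^{-1}(F)$ are the truncated Eagon–Northcott and Buchsbaum–Rim complexes of $\partial$. They have augmentations
$$\Phi^0(F)\to\mathfrak a(F),\qquad\Phi^{-1}(F)\to E(F), \tag{1.1}$$
which are quasi-isomorphisms outside $Z(F)$. If $Z(F)$ is finite, these maps are therefore surjective on $H^i$ in every twist, for $i>0$. If $F=F'\oplus F''$, then $\Phi^b(F)$ has a filtration with quotients
$$\Phi^{b+a}(F')\otimes\textstyle\bigwedge^aF'',\qquad a\ge0. \tag{1.2}$$

Call a complex $C$ *$a$-regular* if $H^i(C(t))=0$ for $i>0$ and $t\ge a-i$. This property passes to extensions, summands and cones. It is also preserved by derived tensor product with a 0-regular sheaf, since such a sheaf has a linear resolution.

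**Lemma 1.5 (cf. [L]).** *For $j=1,2$, the sheaf $G(F_j)(-2)$ is 0-regular with first Chern class $k-1$. Hence $\Phi^b(F_j)$ is $(k-1-2b)$-regular.*

*Proof.* By duality we need $H^p(K(F_j)(1-p))=0$ for $0\le p\le n$. For $p=0$ this is nondegeneracy, for $p=1$ it is connectedness, and for $p\ge2$ it is Kodaira vanishing. The first Chern class is $d-2-(e-1)$. ∎

We write $\mathcal G=G(F_2)(-2)$ and $r=\operatorname{rank}\mathcal G=\binom{e+1}2$.

## §2. Normality from a moving center of projection

**Lemma 2.1.** *Let $j\le m$ and $t\ge0$. If $H^0(\mathcal M_j(t+1))\subset S_{t+1}$ for general $\Lambda$, then $W\cdot H^0(\mathcal M_j(t))\subset S_{t+1}$ for general $\Lambda$.*

*Proof.* Let $x=(x_0,\dots,x_m)$ vary in a small affine open set $\Omega\subset W^{m+1}$. By generic base change, a section of $\mathcal M_j(t)$ extends to a family $f\in R_t\otimes\mathcal O(\Omega)$ of such sections.

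Over each standard chart of $\mathbb P^m$ we can write
$$f(x,w)=\sum_\alpha a_\alpha\bigl(x,x(w)\bigr)P_\alpha(w).$$
Here $w$ lies in the affine cone over $X$, the $P_\alpha$ are fixed forms of degree $j$, and $a_\alpha(x,y)$ is homogeneous of degree $t-j$ in $y$.

Fix $z\in W$. Let $\partial_i$ be the derivation of $\mathcal O(\Omega)$ given by $x_i\mapsto x_i+\varepsilon z$. By the chain rule and Euler's formula,
$$\sum_ix_i\,\partial_if-(t-j)zf=\sum_\alpha\Bigl(\sum_iy_i\,\partial_ia_\alpha\Bigr)P_\alpha .$$
So the left side is a section of $\mathcal M_j(t+1)$, and it lies in $S_{t+1}$.

Also $x_if\in S_{t+1}$ for every $x\in\Omega$. Since $S_{t+1}$ does not depend on $x$, it contains
$$\sum_i\partial_i(x_if)=(m+1)zf+\sum_ix_i\,\partial_if .$$
Subtracting gives $(m+1+t-j)zf\in S_{t+1}$. ∎

**Proposition 2.2.** *Fix $j\le n$. Suppose that for general $\Lambda$ there is an ideal $\mathfrak a\subset\mathcal O_{\mathbb P^m}$ of finite colength with $\mathfrak a\mathcal A\subset\mathcal M_j$, such that*

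1. *$H^0(\mathcal M_j(k))\subset S_k$;*
2. *$R_{k-1}\to H^0((\mathcal A/\mathfrak a\mathcal A)(k-1))$ is surjective.*

*Then $X$ is $k$-normal.*

*Proof.* By (2), $H^0(\mathcal M_j(k-1))$ maps onto $\mathcal M_j/\mathfrak a\mathcal A$. Hence $W\cdot H^0(\mathcal M_j(k-1))$ maps onto $\mathcal M_{j+1}/\mathfrak a\mathcal A$. This space lies in $S_k$ by Lemma 2.1, and $H^0(\mathfrak a\mathcal A(k))$ lies in $S_k$ by (1). So (1) holds for $j+1$. We conclude by induction, since $\mathcal M_n=\mathcal A$. ∎

**Corollary 2.3.** *Let $F_{j-1}\subset F\subset F_j$, with $j\le n$. Suppose that $Z(F)$ is finite, $\Phi^{-1}(F)$ is $(k+1)$-regular, and $H^1(\mathfrak a(F)(k-1-j))=0$. Then $X$ is $k$-normal.*

*Proof.* Put $\mathfrak a=\mathfrak a(F)$, and let $\mathcal M\supset\mathfrak a\mathcal A$ be the image of $F$. By (1.1), $H^0(F(k))$ maps onto $H^0(\mathcal M(k))$, and $H^1(\mathcal M(k-1))=H^2(E(F)(k-1))=0$. For $t\ge k-1$, the space $H^0(F_j(t))$ maps onto $F_j/\mathfrak aF_j$, hence onto $\mathcal M_j/\mathfrak a\mathcal A$. These facts give (1) and (2). ∎

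For $g\ge0$, consider the condition
$$\textstyle\bigwedge^{r+b}\mathcal G\ \text{ is $(-g-b-1)$-regular for every } b\ge-1. \tag{$\mathrm R_g$}$$

**Proposition 2.4.** *$X$ is $k$-normal in each of the following cases:*

(a) *$Z_1$ is finite;*

(b) *$Z_2$ is finite, and either $H^1(\mathfrak a(F_2)(k-3))=0$ or $(\mathrm R_0)$ holds;*

(c) *$Z_3$ is finite and $(\mathrm R_1)$ holds;*

(d) *$Z_4$ is finite and $(\mathrm R_3)$ holds.*

*Proof.* Under $(\mathrm R_g)$, the complex $\Phi^b(F_2)$ is $(k-2-g-3b)$-regular. By (1.2), so is $\Phi^b(F_3)$. Thus (a), (b) and (c) follow from Lemma 1.5 and Corollary 2.3, with $F=F_1,F_2,F_3$ respectively.

For (d), take $F=F_3\oplus z^4\mathcal O(-4)$ with $z\in V$ general. By (1.2), $\Phi^b(F)$ is $(k-4-3b)$-regular. It remains to check that $Z(F)$ is finite.

Let $y\in Z_3$ lie outside the finite set $Z_4\cup Y_7$. By Lemma 1.3, $X_y$ contains a collinear subscheme of length 5. It contains none of length 6, so $Q_3$ has a one-dimensional fiber at $y$. By Lemma 1.4, the lines in question meet $\Lambda$ in a finite set. If $z$ does not vanish on this set, then $z^4$ generates $Q_3$ at $y$. ∎

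**Lemma 2.5.** *Suppose that $X$ is linearly normal, $H^1(\mathcal O_X)=0$ and $Z_2\neq\varnothing$. Put $h=h^0(\mathcal I_X(2))$. Then $\mathcal O^h$ is a direct summand of $\mathcal G$, we have $h<r$, and $(\mathrm R_{r-h-1})$ holds.*

*Proof.* We have $\operatorname{Hom}(\mathcal G,\mathcal O)=H^0(\mathcal I_X(2))$, and $\mathcal G$ is globally generated. Hence $\mathcal G=\mathcal O^h\oplus\mathcal G^+$. As $\mathcal G$ is torsion-free but not locally free, $h<r$.

The group $H^i(\mathcal G(-1-i))$ is dual to $H^p(K(F_2)(2-p))$, where $p=m-i$. It vanishes for $1\le p\le n$ by the hypotheses and Kodaira vanishing. For $p=0$ it comes entirely from $\mathcal O^h$. So $\mathcal G^+$ is $(-1)$-regular. Each summand of $\bigwedge^{r+b}\mathcal G$ involves at least $r+b-h$ factors $\mathcal G^+$. ∎

## §3. Multisecant lines and planes

Given linear forms $x_1,\dots,x_m$, let $C$ be their Koszul complex, twisted so that $C^{-i}$ is a sum of copies of $\mathcal O(2-i)$. Let $C_{\le a}$ be the subcomplex with $i\le a$. For a quadric $q$, consider the condition
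$$q\ \text{ maps to zero in }\ H^0(X,C_{\le2}|_X). \tag{3.1}$$
In Čech terms, this says that $q=\sum x_iw_i$ on $X$, where the $w_i$ are 0-cochains of $\mathcal O_X(1)$ with coboundaries $\sum_hx_hu_{ih}$, and $(u_{ih})$ is an alternating matrix of 1-cocycles of $\mathcal O_X$.

**Definition 3.1.** A point $o\in\mathbb P^N$ is *enveloped* by $X$ if $q(o)=0$ whenever $q$ satisfies (3.1) for some linear forms $x_i$ vanishing at $o$. An *envelope* of $X$ is an irreducible variety $\Sigma\supset X$ of dimension at least $n+2$ whose general point is enveloped.

Every quadric containing $X$ contains every envelope.

**Lemma 3.2.** *Let $\mathcal H$ be an irreducible family of collinear subschemes of $X$ of length 4, whose lines sweep out a variety $\Sigma$ of dimension at least $n+2$. Assume that either*

(a) *$\dim\mathcal H\ge n+2$, or*

(b) *the general member is reduced and $H^1(\mathcal O_X)=0$.*

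*Then $\Sigma$ is an envelope.*

A family as in (a) exists whenever infinitely many fibers of $\pi$ contain a collinear subscheme of length 4.

*Proof.* We have $X\subset\Sigma$ by Lemma 1.4.

Suppose first that a general member has a simple point $p$. The members through $p$ then form a family of dimension at least 2 in case (a), and at least 1 in case (b). Let $B$ be a smooth projective model of it, and let $T\to B$ be the family of lines. The hyperplane class $H$ is nef and big on $T$, and it is trivial on the section contracted to $p$.

The residual subschemes of length 3 form a divisor $D\subset T$ which maps to $X$. Intersecting with the contracted section gives $D\sim3H+\delta$. Here $\delta$ is the pullback of an effective divisor on $B$, supported where $p$ is not simple. So there is an exact sequence
$$0\to\mathcal O_T(-3H)\to\mathcal O_T(\delta)\to\mathcal O_D(\delta)\to0 .$$

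In case (a), $\dim T\ge3$, so $H^0(T,C_{\le2}(-3H))=0$ by Kawamata–Viehweg vanishing. Hence a quadric $q$ satisfying (3.1) is zero in $H^0(T,C_{\le2}(\delta))$. Restrict to a point $o$ outside $\delta$ at which all the $x_i$ vanish. The differentials are zero there, so $q(o)=0$. In case (b), $q$ is already zero in $H^0(X,C_{\le1}|_X)$, and the same argument works with $\dim T\ge2$.

Now suppose that the general member has no simple point. We are then in case (a), so general members occur in infinitely many fibers of $\pi$. By Theorem 1.1 they have the form $2p_1+2p_2$ with $p_1\ne p_2$. By Lemma 1.4, $\dim\Sigma=n+2$. Thus a general $o\in\Sigma$ lies on a complete one-parameter family of these bitangent lines and their limits.

After a finite base change, $p_1$ and $p_2$ are sections of the corresponding cone which miss its vertex. Their difference is a section of an ample line bundle, so they meet. Hence they lie in one connected component of the compact set $\{p\in X:o\in T_pX\}$.

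Let $q$ satisfy (3.1), with $x_i(o)=0$. Since $H^1(X,\mathbb C)\to H^1(\mathcal O_X)$ is onto, we may take the $u_{ih}$ locally constant in the analytic topology. Regard $o$ as a constant vector field on $W^*$. The derivatives $\partial_ow_i$ then glue to holomorphic functions on the above compact set, so they are constants $\kappa_i$ on our component. The linear form $\partial_oq-\sum\kappa_ix_i$ vanishes at $p_1$ and $p_2$, hence at $o$. This gives $q(o)=0$. ∎

**Lemma 3.3.** *Suppose that $Y_n$ contains an irreducible curve whose general fiber satisfies one of the following:*

(a) *it is collinear;*

(b) *$n=6$, and it is coplanar with no four points collinear.*

*Then $e\le3$. If $n=6$ and (a) holds, then $e=2$.*

*Proof.* We identify linear spaces with subspaces of $W^*$. Let $y$ be a general point of the curve and $L=L_y$. Write $X_y=\{p_1,\dots,p_n\}$, with span $U$ and tangent spaces $T_i$. By Theorem 1.1, $T_i/p_i$ maps isomorphically onto a hyperplane $\ker\omega_i$ of $W^*/L$, and the $\omega_i$ are independent. Choose a basis $v_0,\dots,v_n$ of $W^*/L$ with $\omega_i(v_h)=\delta_{ih}$. Let $\lambda_i:\ker\omega_i\to(T_i+U)/U$ be the natural lift.

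*Step 1: a common tangent space.* The spaces near $L$ that meet $X$ in $n$ points form a manifold of codimension $n$ in the Grassmannian. Its tangent space is
$$\{\alpha\in\operatorname{Hom}(L,W^*/L):\omega_i(\alpha(p_i))=0\text{ for all }i\}.$$
As $\Lambda$ is general, all these spaces satisfy (a), respectively (b). So the velocities $\lambda_i(\alpha(p_i))$ are the values of a linear map $U\to W^*/U$.

Take $\alpha=z\otimes v$ with $z(p_h)=0$ and $v\in\{v_0,v_h\}$. Let $(b_i)_{i\ne h}$ be one coordinate of the vectors $\lambda_i(v)$. Then multiplication by $(b_i)$ is an endomorphism of the space of linear forms on $U$ vanishing at $p_h$. In case (a) this space has dimension 1. In case (b) it has dimension 2, and the $p_i$ give at least three distinct eigenlines of the transpose. In both cases the endomorphism is scalar.

Thus $\lambda_i(v_h)$ is independent of $i$, for each $0\le h\le n$. So all the $T_i$ lie in one space $\Pi\supset U$ with $\Pi/U\cong W^*/L$.

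Let $\Sigma$ be swept out by the spans $U$ as $L$ moves in the above manifold. It contains $X$, because $p_1$ moves in all directions. Its tangent spaces along $U$ lie in $\Pi$.

In case (b) this gives $\dim\Sigma\le n+3$, while $\Sigma\cap\Lambda$ contains a line. By Bertini's theorem $\Sigma\cap\Lambda$ equals that line. Hence $\Sigma$ is linear and $e=3$.

*Step 2: the second fundamental form in case (a).* Now $\dim\Sigma=n+2$. The lines over our curve all pass through one general point $o\in\Sigma$, and $\Pi=T_o\Sigma$.

For $x\in U$, and tangent vectors $\alpha,\alpha'$ to the family of lines, let $\Theta_x(\alpha,\alpha')\in W^*/\Pi$ be the second derivative of a point moving with the line and starting at $x$. All first derivatives lie in $\Pi$, so this is well defined and linear in $x$. Since $p_i$ moves on $X$ and $T_i\subset\Pi$, we have $\Theta_{p_i}(\alpha,\cdot)=0$ whenever $\alpha(p_i)=0$.

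Let $z_i\in U^*$ vanish at $p_i$. Take $i\ne h$, $v\in\{v_0,v_i\}$ and $v'\in\{v_0,v_h\}$. Then $\Theta_x(z_i\otimes v,z_h\otimes v')$ vanishes at $x=p_i$ and at $x=p_h$, hence for all $x$. So the second fundamental form of $\Sigma$ at $o$ is
$$\mathrm{II}_o=\sum_{i=1}^n\nu_i\,\omega_i^2,\qquad\nu_i\in W^*/\Pi .$$

As in Lemma 3.2, any two of the $p_i$ collide somewhere over our curve. By Theorem 1.1, $\pi$ is there a cross-cap with $n-2$ transversal sheets, so the local monodromy interchanges the two points. The monodromy is therefore transitive, and the $\nu_i$ are either all zero or all nonzero.

If they are zero, $\Sigma$ is linear and $e=2$. Otherwise, for general linear forms $\xi,\xi'$ on $W^*/\Pi$, the ratios $\xi'(\nu_i)/\xi(\nu_i)$ are the eigenvalues of a fixed pencil of quadrics. They are thus constant along the curve, and equal by transitivity. So $\mathrm{II}_o$ is spanned by one quadric of rank $n$. Its prolongation is zero, so the third fundamental form vanishes and $\Sigma$ is a hypersurface in its span (Segre; see [GH, §1]). Hence $e=3$.

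*Step 3: excluding $n=6$, $e=3$ in case (a).* Here $\mathrm{II}_o$ has rank 6. So the fiber of the Gauss map through $o$ is a plane $\mathbb P^2$ [GH, §2], and it contains our lines through $o$. The $p_i$ trace a reduced sextic $D\subset X\cap\mathbb P^2$. The Gauss fibers form a six-dimensional family, whose derivative is an injective map
$$M:\mathcal O_{\mathbb P^2}^6\to N_{\mathbb P^2/\Pi}=\mathcal O_{\mathbb P^2}(1)^6 .$$

Let $\mathcal N=T_\Pi|_D/T_X|_D$, a bundle of rank 2. It is a quotient of $N_{D/\Pi}=\mathcal O_D(6)\oplus\mathcal O_D(1)^6$. The summand $\mathcal O_D(6)$ injects into $\mathcal N$, since our general line is not tangent to $X$. As the plane moves, $D$ moves inside $X$. Hence we get a surjection
$$\operatorname{coker}M\to\mathcal N/\mathcal O_D(6).$$
It follows that $D=\{\det M=0\}$. Then $\operatorname{coker}M$ is torsion-free of rank one on $D$, so the surjection is an isomorphism.

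Since $\chi(\operatorname{coker}M(-2))=0$, we obtain $\chi(\mathcal N(-2))=\chi(\mathcal O_D(4))=15$. By Riemann–Roch, $\deg\mathcal N(-2)=33$. But $\det\mathcal N=(\det N_X)(-1)|_D$, so this degree is divisible by 6 by Theorem 1.2(b). This is a contradiction. ∎

**Lemma 3.4.** *Let $e\ge4$ and $t\in\{1,2\}$. Consider an irreducible family of $t$-planes meeting $X$ in finite schemes of length at least 2. Suppose that a general $\Lambda$ meets some general member in a hyperplane of that member. Then projection from a general member $U$ is birational on $X$.*

*Proof.* Suppose not. Then for general $p\in X$ there is another point $p'\in X\cap\langle U,p\rangle$ outside $U$, itself general in $X$. By generic smoothness $T_{p'}X\subset\langle U,T_pX\rangle$. Put $u=\langle p,p'\rangle\cap U$. For fixed $U$, let $u$ range over a set of dimension $a$. Let $\Sigma_0$ be the variety swept out by $u$ as $U$ also varies.

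Suppose $a\ge1$. Then $\dim(\Sigma_0\cap\Lambda)\ge a-1$, so $\dim\Sigma_0\ge n+1+a$. Each $u$ comes from a family of pairs $(p,p')$ of dimension at least $n-a$. So the triples $(u,p,p')$ have dimension at least $2n+1$, and $(p,p')$ is a general point of $X\times X$. Terracini's lemma gives $\dim\operatorname{Sec}X\le n+t+1$, contradicting Theorem 1.2(c).

Suppose $a=0$. Then $T_{p'}X\subset\langle u,T_pX\rangle$, and hence
$$T_u\Sigma_0\subset\langle T_pX,T_{p'}X\rangle\subset\langle u,T_pX\rangle .$$
By Terracini's lemma the join of $\Sigma_0$ and $X$ has dimension at most $n+1$, so it misses $\Lambda$. But this join contains a line of $U$ through $u$: either a line to another point of $U\cap X$, or a tangent line to $U\cap X$ at $u$. This line meets any $\Lambda$ that contains a hyperplane of $U$, a contradiction. ∎

**Lemma 3.5.** *Let $n=6$ and $e=5$. Suppose that an irreducible family of lines meeting $X$ in length at least 5 sweeps out a variety $\Sigma$ of dimension 8 and degree 4. Then $X$ is linearly normal.*

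*Proof.* By Lemma 1.4, $X\subset\Sigma$, so $\Sigma$ has minimal degree. It is therefore a cone over a smooth variety $\Sigma_0$ of dimension at most 4. The tangent space of $\Sigma$ is constant along the fibers of $X\dashrightarrow\Sigma_0$, so these have dimension at most 2 by Theorem 1.2(d). Hence $\Sigma_0=\mathbb P^1\times\mathbb P^3$, and the vertex is a $\mathbb P^3$.

The map $f:X\dashrightarrow\mathbb P^1$ is defined off the vertex. The indeterminacy locus of a pencil is empty or of codimension two, so $f$ is a morphism. Thus $X$ lies in $\mathbb P(\mathcal E)$, where $\mathcal E=\mathcal O^4\oplus\mathcal O(1)^4$ and $H^0(\mathcal E)=W$. Each fiber $X_t$ of $f$ is a fivefold in a ruling $\mathbb P^7_t$.

By Lemma 1.4, the Gauss map has degree at most 2 on our general line. On a line projecting onto $\mathbb P^1\times\{\mathrm{pt}\}$ it has degree 3. So our lines lie in the rulings and fill the general one. Lemma 1.4 also gives $\mu_p\le3$, so they meet $X$ in length at least 2 away from the vertex. Hence the general $X_t$ spans $\mathbb P^7_t$. It is smooth, and connected because $5+5\ge7$. By Theorem 1.2(c) it is linearly normal.

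No special fiber lies in a hyperplane of its ruling. Such a fiber would be a hypersurface in $\mathbb P^6$. The general fiber would then have the sectional genus of a plane curve of the same degree, and would be degenerate.

Therefore $\mathcal E\to f_*\mathcal O_X(1)$ is a fiberwise injective map of bundles of rank 8. It is an isomorphism, and $R_1=W$. ∎

**Lemma 3.6.** *If $X$ is a scroll over a curve, then $Z_1$ is finite or $X$ has minimal degree.*

*Proof.* Write $f:X=\mathbb P(\mathcal E)\to B$. For every divisor $D_2$ of degree 2 on $B$, the map $W\to H^0(\mathcal E|_{D_2})$ is onto. Indeed, distinct rulings are disjoint, and the linear forms vanishing on a ruling generate its twisted conormal bundle $\mathcal O(1)$. Each ruling meets $L_y$ in at most one reduced point, so $f$ embeds $X_y$ in $B$.

Let $\Gamma\subset X_y$ be minimal among the subschemes that are not 1-normal. It spans some $\mathbb P^t$ and has length $t+2$. Choose $\Gamma'\subset\Gamma$ of length $t$, and write $f(\Gamma)=f(\Gamma')+D_2$.

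The linear relation on $\Gamma$ is a functional $\varphi$ on $H^0(\mathcal E|_{f(\Gamma)})$ which kills $W$, and it determines $\Gamma$. By the surjectivity above, $\varphi$ is determined by its restriction to $\mathcal E(-D_2)|_{f(\Gamma')}$. This restriction factors through a line bundle on $\Gamma'$. Counting $\Gamma'$, $D_2$ and $[\varphi]$, we see that such schemes $\Gamma$ depend on at most $tn+2+(t-1)=tm+1$ parameters.

Meeting $\Lambda$ in a hyperplane imposes $tm$ conditions on a $t$-plane. So if $Z_1$ is infinite, equality holds for some $t$, and all the above data are general. Then a general point of the span of $t$ general points of $X$ lies in the span of two general rulings. Thus $N=2n-1$, and $W\cong H^0(\mathcal E|_{D_2})$ for every $D_2$. The sections vanishing at a point $b$ now trivialize $\mathcal E(-b)$. Hence $d=n=e+1$. ∎

## §4. Adjoint forms

Note that $H^0(\mathcal G(-1))=H^0(\omega_X(n-1))$. For $j=1,2$, put $E_j(y)=H^0(K(F_j)\otimes\mathbb C(y))$. There is an exact sequence
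$$0\to\operatorname{Tor}_1(\mathcal A,\mathbb C(y))\to E_j(y)\to H^0(\mathcal I_{X_y/L_y}(j))\to0, \tag{4.1}$$
whose first term has dimension $l(y)$. The space $E_2(y)$ is dual to the fiber of $\mathcal G$ at $y$.

**Proposition 4.1.** *Let $e\ge4$, and let $\Sigma$ be an envelope of $X$. Put $\rho=2e-1$ if $\Sigma$ has dimension $n+2$ and minimal degree, and $\rho=2e$ otherwise. Then each set $\Sigma\cap L_y$ imposes at least $\rho$ conditions on quadrics, and $(\mathrm R_{\rho-m})$ holds.*

*Proof.* The set $\Sigma\cap\Lambda$ spans $\Lambda$. So it imposes at least $e-1$ conditions on quadrics, and at least $e$ unless it consists of $e-1$ points. For every $y$, the reduced scheme $\Sigma\cap L_y$ has no component in $\Lambda$, and it spans $L_y$. It therefore imposes at least $e$ further conditions. Each of its components meets $\Lambda$ in general points of $\Sigma$, so enveloped points are dense in it.

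Suppose that $\eta\in E_2(y)$ is killed by all sections of $\mathcal G(-1)$. Let $q$ be a quadric representing its image in (4.1). We claim that $q$ satisfies (3.1) for the equations $x_1,\dots,x_m$ of $L_y$.

On $\mathbb P^m$, the Koszul complex $C$ resolves $\mathbb C(y)$. Write $K=K(F_2)$. By Serre duality, the map
$$E_2(y)=H^0(K\otimes C)\to H^m(K(2-m))=H^0(\mathcal G(-1))^*$$
induced by $C\to C/C_{\le n}$ is the transpose of evaluation at $y$. So $\eta$ comes from $H^0(K\otimes C_{\le n})$. Since $H^0(F_2\otimes C_{\le n})=H^0(\mathcal O_{L_y}(2))$, the quadric $q$ maps to zero in $H^0(X,C_{\le n}|_X)$. Finally, $H^{i-1}(\mathcal O_X(2-i))=0$ for $3\le i\le n$. Hence $H^0(X,C_{\le2}|_X)$ injects into that group, which proves the claim.

Thus $q$ vanishes on $\Sigma\cap L_y$. Let $\mathcal G'$ be the cone of $H^0(\mathcal G(-1))\otimes\mathcal O(1)\to\mathcal G$. By (4.1), the fiber of $\mathcal H^0(\mathcal G')$ at $y$ has dimension
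$$\beta(y)\le r-\rho+l(y).$$
A minimal local presentation shows that $\mathcal H^{-s}(\bigwedge^p\mathcal G')$ is supported where $\beta\ge p-s$.

Put $g=\rho-m$. For $p\ge r-g$, this support lies in $Y_{m-s}$, which has dimension at most $s$. So for these $p$ no twist of $\bigwedge^p\mathcal G'$ has higher cohomology. For every $p$, the complex $\bigwedge^p\mathcal G'$ is 0-regular.

Now $\bigwedge^{r+b}\mathcal G$ is filtered by sums of copies of $(\bigwedge^{r+b-i}\mathcal G')(i)$. Those with $i\le g+b$ have no higher cohomology in any twist. The others are $(-g-b-1)$-regular. ∎

**Proposition 4.2.** *Suppose that $e\ge n-1$, that $Z_2$ is finite, and that $H^0(\omega_X(n-1))\ne0$. Then either $H^1(\mathfrak a(F_2)(k-3))=0$, or $e=n-1$ and some fiber contains four distinct collinear points.*

*Proof.* Assume that the second alternative fails. Fix a nonzero $\omega\in H^0(\omega_X(n-1))$. It defines a section $s$ of $\mathcal G(-1)$ for every center disjoint from $X$, and $s$ depends algebraically on the center.

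Let $\mathfrak a'\subset\mathfrak a(F_2)$ be the ideal of maximal minors of $(\partial^*,s)$. Let $\mathcal G'$ now be the cone of $s:\mathcal O(1)\to\mathcal G$. The Eagon–Northcott complex gives a map $(\bigwedge^{r-1}\mathcal G')(2-k)\to\mathcal O$ with image $\mathfrak a'$, and its source is $(k-2)$-regular. So forms of degree $k-3$ map onto $H^0$ of its cone, twisted by $k-3$.

We will show that each $y\in Z_2$ is an isolated zero of $\mathfrak a'$. The part of that cone supported on $Z_2$ then splits off. Hence forms of degree $k-3$ map onto $\mathcal O/\mathfrak a(F_2)$, as required.

Fix $y\in Z_2$. Put $\Gamma=X_y$, $l=l(y)$ and $I=H^0(\mathcal I_{\Gamma/L_y}(1))$. Multiplication by $b\in I$ maps $E_1(y)$ to $E_2(y)$, and it kills the $\mathcal O_\Gamma$-module $\operatorname{Tor}_1$ in (4.1). Composing with $s(y)$, we obtain a bilinear form $\beta$ on $I$.

*Step 1: $\beta$ is nondegenerate.* Let $U\cong\mathbb P^t$ be the span of a minimal subscheme of $\Gamma$ which is not 2-normal. By Lemma 1.3, $t\le2$. The fibers of $\pi$ contain only finitely many such subschemes. Hence $U$ is general in its family, and $\Lambda$ is general among the centers meeting $U$ in a hyperplane.

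By Lemma 3.4, projection from $U$ maps $X$ birationally onto a variety $X_U$ of codimension $c=e-t-1\ge1$. A general space $L\supset U$ of dimension $e-1$ projects to a space that misses $X_U$. Since $U\cap X$ is a local complete intersection, $L\cap X=U\cap X$ as schemes. In particular $\Gamma=U\cap X$ and $\dim I=c$.

Choose general points $p_1,\dots,p_c\in X$, and put $L_0=\langle U,p_1,\dots,p_c\rangle$. By the general position theorem for $X_U$,
$$L_0\cap X=\Gamma\sqcup\{p_1,\dots,p_c\}$$
as schemes. Specialize $L$ to $L_0$ through spaces containing $U$, with the center tending to a general hyperplane of $L_0$.

Along this family, the presentation matrix of $\mathcal A$ at the point corresponding to $L$ is $0\oplus\operatorname{diag}(f_1,\dots,f_c)$, where each $f_i$ vanishes at $L_0$. A form $a\in I$ has image $(0,a_1,\dots,a_c)$ in $B_0$, and the $a_i$ are coordinates on $I$. The form $a$ lifts to $E_1$ with $B_1$-components $a_i/f_i$, up to sign. Therefore
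$$\beta(b,a)=\sum_{i=1}^c\frac{s_i\,a_ib_i}{f_i}+(\text{a form regular at }L_0),$$
where $s_i(L_0)\ne0$ because $\omega(p_i)\ne0$. So $f_1\cdots f_c\det\beta$ is nonzero at $L_0$. Thus $\beta$ has rank $e-t-1$ for general $L$.

*Step 2: a bound for the rank if $y$ is not isolated.* Work locally at $y$, with $\mathcal O(1)$ trivialized and a minimal presentation of $\mathcal A$. Then $B_0$ has rank $l$, and its fiber at $y$ is $\mathcal O_\Gamma$. Write $\hat a\in B_0$ for the image of $a\in F_1$.

Multiplication by a linear form $b$ lifts to a chain map $K(F_1)\to K(F_2)$, which we choose linear in $b$. Call its components $\mu_b$ in degree 0 and $T_b$ in degree 1. The regular bilinear form $s(\mu_b(a,0))$ extends $\beta$, and we denote it by $\beta$ too. For $b\in I$ we have $T_b(y)=0$.

Suppose that $y$ is not an isolated zero of $\mathfrak a'$. Take an arc in this zero set, centered at $y$ and not contained in $Z_2$, with parameter $\tau$. Along it $s=\varphi\circ\partial$ for some $\varphi\in B_0^*\otimes\mathbb C((\tau))$. Hence
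$$\beta(b,a)=\varphi(T_b\hat a).$$
If $\varphi$ were regular, $\beta$ would vanish on $I$ at $\tau=0$, contradicting Step 1. So $\varphi=\tau^{-\nu}\varphi_0$ with $\nu>0$ and $\varphi_0(0)\ne0$. Since $s$ is regular, the functional $\varphi_0(0)$ on $\mathcal O_\Gamma$ kills all quadrics.

Let $\Gamma_1\subset\Gamma$ be the smallest subscheme through which $\varphi_0(0)$ factors. It is not 2-normal. Put $u=\dim\langle\Gamma_1\rangle+1\ge2$. Choose linear forms $b_1,\dots,b_u$ such that the functionals $\varphi_0T_{b_i}$ are independent at $\tau=0$. Their common kernel $B'\subset B_0$ is a direct summand of rank $l-u$.

We have $\varphi_0(T_{b_i}\hat a)=\tau^\nu\beta(b_i,a)$. So we can write $\hat a=a'+\tau^\nu a''$, linearly in $a\in F_1$, with $a'\in B'$ and $a''\in B_0$. For $b\in I$ it follows that
$$\beta(b,a)\equiv\varphi(T_ba')\pmod\tau .$$
At $\tau=0$, the map $a\mapsto a'$ has rank $t+1$ and kernel $I$. We can therefore lift $I$ to a submodule of $F_1$ which maps into a summand of $B'$ of rank $l-u-t-1$. Thus $\beta$ has rank at most $l-u-t-1$ on $I$.

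Comparing with Step 1 gives $e\le l-u$. Since $e\ge n-1$, $l\le n+1$ and $u\ge2$, we must have $e=n-1$, $l=n+1$ and $u=2$. Then $\Gamma$ is reduced, and $\Gamma_1$ contains four collinear points. This contradicts our assumption. ∎

## §5. Castelnuovo regularity in dimensions 5 and 6

We begin with small codimension.

**Proposition 5.1.** *If $e=2$, then $X$ is $k$-normal.*

*Proof.* Here $V=\mathbb Cz$, and all fibers are collinear. Let $\mathcal I_i$ be the ideal of the reduced scheme $Y_i$. The Fitting ideal of $Q_{j-1}$ defines $Y_{j+1}$ as a set, where we put $Q_{-1}=\mathcal A$. It has the expected codimension, and it is reduced at normal crossing points with $j+1$ sheets. So it equals $\mathcal I_{j+1}$, and $Y_{j+1}$ is Cohen–Macaulay (cf. [KLU]). The sheaf $\mathcal M_j/\mathcal M_{j-1}$ is generated by $z^j$, is killed by $\mathcal I_{j+1}$, and has support $Y_{j+1}$. Hence
$$\mathcal M_j/\mathcal M_{j-1}\cong\mathcal O_{Y_{j+1}}(-j). \tag{5.1}$$

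Let $\nu:D_i\to Y_i$ be the space of ordered $i$-tuple points, which is smooth by [MM]. For $1\le i\le n$, the iterated Poincaré residue of $\omega_{\mathbb P^m}(Y_1)$ gives
$$(\mathcal I_{i+1}/\mathcal I_i)(d-m-1)\cong(\nu_*\omega_{D_i})^{\mathrm{sgn}}, \tag{5.2}$$
where the superscript denotes the alternating part for the symmetric group.

Indeed, both sides are maximal Cohen–Macaulay sheaves on $Y_i$, so it suffices to check (5.2) in codimension one. It is clear at normal crossings with $i$ or $i+1$ sheets. The remaining case is a cross-cap $u^2=wv^2$ with $i-2$ transversal sheets. There the residue is $d\sqrt w$, times a unit and the differentials of the remaining coordinates. This generates the alternating forms.

Also $\mathcal I_1(d-m-1)=\omega_{\mathbb P^m}$. Kodaira vanishing now gives
$$H^p(\mathcal I_i(t))=0\qquad(p>0,\quad t\ge d-m=k-n+1). \tag{5.3}$$

We apply Proposition 2.2 with $j=n-1$ and $\mathfrak a=\mathcal I_{n+1}$. Condition (1) follows from (5.1) and (5.3). These also show that $H^0(F_{n-2}(k-1))$ maps onto $F_{n-2}/\mathfrak aF_{n-2}$, and that $H^1(\mathcal M_{n-2}(k-1))=0$. So for (2) it remains to prove that $H^1(\mathfrak aQ_{n-2}(k-1))=0$.

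This sheaf contains $(\mathcal I_{n+1}/\mathcal I_n)(d-m-1)$ with finite colength. By (5.2) and duality, it suffices to show that the curve $D_n$ carries no nonzero alternating locally constant function. On each component of $D_n$, the section $z(p_1)-z(p_2)$ of $\nu^*\mathcal O(1)$ has a zero. This point is fixed by a transposition, so such a function vanishes. ∎

**Proposition 5.2.** *If $e=3$, then $X$ is $k$-normal.*

*Proof.* If $Z_2$ is empty, apply Proposition 2.4(b). This covers the case where $X$ lies on two independent quadrics. For then their intersection misses $\Lambda$, and every fiber lies in a complete intersection of two conics.

Otherwise $h^0(\mathcal I_X(2))\le1$ and $r=6$. By Theorem 1.2 and Lemma 2.5, $(\mathrm R_4)$ holds. The set $Z_4$ is finite, by Theorem 1.1 if $n=5$, and by Lemmas 1.3 and 3.3 if $n=6$. Apply Proposition 2.4(d). ∎

**Proposition 5.3.** *If $e\ge4$ and $Z_2$ is finite, then $X$ is $k$-normal.*

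*Proof.* We may assume $Z_2\ne\varnothing$. If $e\le n-2$, then $(\mathrm R_0)$ holds by Theorem 1.2 and Lemma 2.5, and Proposition 2.4(b) applies.

If $X$ is a scroll over a curve, use Lemma 3.6 and Proposition 2.4(a). A variety of minimal degree has $k=1$ and is linearly normal.

In the remaining cases Proposition 4.2 applies, by Theorem 1.2(e). Its first alternative gives the result by Proposition 2.4(b). In its second alternative $H^1(\mathcal O_X)=0$, so Lemma 3.2(b) provides an envelope. Then $(\mathrm R_0)$ holds by Proposition 4.1, and Proposition 2.4(b) applies again. ∎

**Theorem 5.4.** *Every smooth nondegenerate complex projective fivefold of degree $d$ and codimension $e\ge1$ satisfies $\operatorname{reg}X\le d-e+1$.*

*Proof.* This is clear for hypersurfaces. By Theorem 1.2(a) and Propositions 5.1–5.3, it remains to prove $k$-normality when $e\ge4$ and $Z_2$ is infinite.

All but finitely many fibers have length at most 5. By Lemma 1.3, infinitely many fibers contain a collinear subscheme of length 4. So $X$ has an envelope by Lemma 3.2(a). Since $2e-1-m\ge1$, Proposition 4.1 gives $(\mathrm R_1)$.

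The general fiber over a curve in $Z_3$ would consist of five collinear points, which Lemma 3.3 excludes. So $Z_3$ is finite, and Proposition 2.4(c) applies. ∎

**Theorem 5.5.** *Every smooth nondegenerate complex projective sixfold of degree $d$ and codimension $e\ge1$ satisfies $\operatorname{reg}X\le d-e+1$.*

*Proof.* As before, we may assume that $e\ge4$ and that $Z_2$ is infinite. All but finitely many fibers have length at most 6. By Lemmas 1.3 and 3.3, $Z_4$ is finite, and infinitely many fibers contain a collinear subscheme of length 4. So $X$ has an envelope by Lemma 3.2(a). By Proposition 2.4(d), we are done whenever $(\mathrm R_3)$ holds.

If $e\ge6$, then $(\mathrm R_4)$ holds by Proposition 4.1.

Let $e\le5$, so that $H^1(\mathcal O_X)=0$. Suppose that $X$ is linearly normal, which is automatic for $e=4$. By the splitting in Lemma 2.5, the quadrics containing $X$ restrict injectively to a general $L_y$. They vanish on the envelope, so $r-h\ge2e-1\ge7$ by Proposition 4.1. Hence $(\mathrm R_6)$ holds.

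Finally, let $e=5$ and suppose that $X$ is not linearly normal. Proposition 4.1 gives $(\mathrm R_2)$. If $Z_3$ is finite, Proposition 2.4(c) applies. Otherwise, by Lemma 1.3, infinitely many fibers contain a collinear subscheme of length 5. By Lemmas 1.4 and 3.2(a), an irreducible family of the corresponding lines sweeps out an envelope $\Sigma$ of dimension 8. By Lemma 3.5, $\Sigma$ does not have minimal degree. So Proposition 4.1 applies with $\rho=10$ and gives $(\mathrm R_3)$. ∎

**Corollary 5.6.** *The homogeneous ideal of a smooth nondegenerate complex projective fivefold or sixfold is generated in degrees at most $d-e+1$.*

**Remark 5.7.** Hypersurfaces and varieties of minimal degree attain (0.1), so no smaller additive constant is possible. We do not prove the conjecture for smooth varieties of dimension at least 7. Lemma 2.1 holds in every dimension. The restriction $n\le6$ is used in the analysis of multisecant lines and planes, and in the inequalities that make $(\mathrm R_3)$ sufficient.
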